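\documentclass[12pt,reqno]{amsart}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Conjecture}[Theorem]{Conjecture}

\newcommand{\CC}{\mathbf C}
\renewcommand{\P}{\mathbf P}
\newcommand{\ux}{\mathbf x}
\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathcal E}
\newcommand{\J}{\mathcal J}
\newcommand{\K}{\mathcal K}
\newcommand{\R}{\mathcal R}
\newcommand{\Y}{\mathcal Y}
\newcommand{\ga}{\mathfrak a}
\newcommand{\gp}{\mathfrak p}
\newcommand{\bsep}{\beta_{\mathrm{sep}}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dbar}{\bar\partial}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\demo}{\noindent {\sc Proof.}\;}

\begin{document}
\title[separating degree]{On the separating degree of a reductive group}
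\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\parbox{11.8cm}{\small
{\sc Abstract:} Let $G$ be a connected complex reductive group of rank $r$, and $V$ a representation whose weights have length at most $d$. We prove that the invariants of degree at most $c\,d^{\,r+\eps}$ separate the closed orbits in $V$, and hence define its null cone. The constant $c$ depends only on $G$ and $\eps$. The exponent $r$ is optimal, and for a simple group it is attained by the irreducible representations. For forms of order $d$ in $n$ variables, Hilbert's null forms are therefore cut out in degree $d^{\,n-1+o(1)}$ and no sooner, and the ring of invariants is generated in degree at most $d^{\,2n-2+o(1)}$.}

\bigskip

\section{Introduction}

\subsection{}
The coefficients of the Hessian of a binary $d$-ic cut out the $d$-th powers of linear forms. Chipalkatti~\cite{Chipalkatti} asked in which degree their ideal becomes saturated, and placed the answer between about $\sqrt{d/2}$ and $d+2$. The prototype of such questions concerns the invariants themselves. Hilbert~\cite{Hilbert} made his finiteness theorem effective by bounding the degrees of invariants which cut out the null forms, and the general degree bounds of Popov and Derksen also rest on an estimate for this number.

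In this paper we find its exponent of growth in $d$, for forms in any number of variables, and more generally for any reductive group. The statements are collected in~\S\ref{section.results}. We work over $\CC$, and refer to~\cite{DK} for invariant theory and to~\cite{Lazarsfeld} for multiplier ideals.

\subsection{Representations of $G$}
Let $G$ be a connected reductive group, with a maximal torus $T$ of dimension $r \ge 1$. Choose a maximal compact subgroup $K$ such that $T\cap K$ is a maximal torus of $K$, and a $K$-invariant inner product on $\gp=\sqrt{-1}\,\mathrm{Lie}\,K$. This gives a Euclidean norm on the characters of $T$. For $d \ge 1$, a representation has \emph{size at most $d$} if all its weights have length at most $d$. Every representation will carry a $K$-invariant Hermitian norm. The irreducible representation of highest weight $\lambda$ is denoted by $S_\lambda$.

\subsection{The ring of invariants}
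Let $A=\CC[V]^G$, let $\R:\CC[V]\to A$ be the Reynolds operator, and let $\pi:V\to Y=\mathrm{Spec}\,A$ be the quotient map. Each fibre of $\pi$ contains exactly one closed orbit, and disjoint closed $G$-stable sets have disjoint closed images. The fibre through $0$ is the \emph{null cone}. Define
\begin{itemize}
\item $\sigma(V)$ to be the least $m$ such that the homogeneous invariants of degrees $1,\dots,m$ have the null cone as their zero set;
\item $\bsep(V)$ to be the least $m$ such that any two closed orbits are distinguished by an invariant of degree at most $m$;
\item $\beta(V)$ to be the least $m$ such that $A$ is generated in degrees at most $m$.
\end{itemize}
Then $\sigma(V)\le\bsep(V)\le\beta(V)$.

\subsection{}
For binary forms, Jordan's bound on $\beta$ has order $d^6$ (see~\cite{KW}); Han~\cite{Han} has recently given a cubic threshold for the degrees of their systems of parameters. For general $G$, Hilbert's method was made explicit by Popov~\cite{Popov}, and Hiss bounded $\sigma$ by the degree of an orbit closure (see~\cite{DKraft}). The best general estimates that we know are those of Derksen~\cite{Derksen}: if $V$ has size at most $d$, then
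\begin{equation}\label{derksen}
\sigma(V)=O(d^{\,\dim G}),\qquad
\beta(V)\le\max\{2,\tfrac38\,\dim Y\cdot\sigma(V)^2\}.
\end{equation}
For a torus, $\sigma(V)=O(d^r)$ is elementary (compare~\cite{Wehlau}). Lower bounds for other groups have been obtained by reduction to a torus, notably by Derksen and Makam~\cite{DM}. Thus the exponent was known to lie between $r$ and $\dim G$.

\subsection{A summary of results}\label{section.results}
The exponent is the rank.

\begin{Theorem}\sl\label{theorem.upper}
For each $\eps>0$ there is a constant $c=c(G,\eps)$ such that every representation $V$ of size at most $d$ satisfies
\[ \sigma(V)\le\bsep(V)\le c\,d^{\,r+\eps}. \]
\end{Theorem}

The bound does not involve $\dim V$. The proof is prepared in \S\S\ref{section.torus}--\ref{section.isolate} and completed in~\S\ref{section.upper}.

\begin{Theorem}\sl\label{theorem.lower}
There is a constant $c'=c'(G)>0$ with the following properties.
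\begin{enumerate}
\item[(i)] For all large $d$, some $V$ of size at most $d$ has $\sigma(V)\ge c'd^{\,r}$.
\item[(ii)] If $G$ is simple, then $\sigma(S_\lambda)\ge c'|\lambda|^r$ for all but finitely many $\lambda$.
\end{enumerate}
\end{Theorem}

This is much easier, and is proved in~\S\ref{section.lower}. Together, the two theorems show that for a simple group both $\sigma(S_\lambda)$ and $\bsep(S_\lambda)$ equal $|\lambda|^{r+o(1)}$. A standard Koszul argument, given in~\S\ref{section.koszul}, transfers the upper bound to generators.

\begin{Theorem}\sl\label{theorem.generators}
We have $\beta(V)\le\dim Y\cdot\sigma(V)$. Hence $\beta(V)\le c\,d^{\,r+\eps}\dim V$ if $V$ has size at most $d$.
\end{Theorem}

For $SL_n$ acting on forms of order $d$, with $n$ fixed, the orders of growth compare as follows.
\[ \begin{array}{c|cc|cc}
n & \sigma \text{ by (\ref{derksen})} & \sigma \text{ and } \bsep \text{ (sharp)} & \beta \text{ by (\ref{derksen})} & \beta \text{ by Theorem \ref{theorem.generators}} \\ \hline
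3 & d^{8} & d^{2+o(1)} & d^{18} & d^{4+o(1)} \\
4 & d^{15} & d^{3+o(1)} & d^{33} & d^{6+o(1)} \\
n & d^{n^2-1} & d^{n-1+o(1)} & d^{2n^2+n-3} & d^{2n-2+o(1)}
\end{array} \]
In particular, two nonsingular forms of order $d\ge3$ are $SL_n$-equivalent as soon as their invariants agree up to degree $d^{\,n-1+o(1)}$.

\medskip

The proof of Theorem~\ref{theorem.upper} has three parts. First, any orbit lies in a $G$-stable cone $W$ of \emph{bounded} dimension, on which square-integrable differentials can be converted into polynomials at little cost in degree. Secondly, B\'ezout's theorem bounds the volume of each subvariety of $Y$ from below, in terms of $d^r$ and of $\sigma(V)$ itself. Thirdly, the method of Angehrn and Siu~\cite{AS}, applied on $W$ with invariant data, turns these volume bounds into separating invariants. The resulting inequality has $\sigma(V)$ on its right-hand side with an exponent less than $1$, and so can be solved.

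We have not removed the $\eps$, and we have not found the exponent for $\beta$. For forms it is now known to lie between $n-1$ and $2n-2$.

\begin{Conjecture}\sl
The bound in Theorem~\ref{theorem.upper} also holds for $\beta(V)$.
\end{Conjecture}

\section{Bounds coming from the torus}\label{section.torus}

\subsection{}\label{section.lower}
We begin with Theorem~\ref{theorem.lower}. The use of weights which do not differ by roots follows~\cite{DM}. Fix linearly independent characters $\nu_1,\dots,\nu_r$, and for an integer $b$ put
\[ \mu_0=-\nu_1,\qquad \mu_j=b\,\nu_j-\nu_{j+1}\quad(1\le j<r),\qquad \mu_r=(b-1)\,\nu_r. \]

\begin{Lemma}\sl\label{lemma.lower}
If $b$ is large enough, and $\mu_0,\dots,\mu_r$ are weights of $V$, then $\sigma(V)\ge b^{r-1}(b-1)$.
\end{Lemma}

\demo The integer relations among the $\mu_j$ are the multiples of $\sum n_j\mu_j=0$, where $n_r=1$ and $n_j=b^{r-1-j}(b-1)$ for $j<r$. For large $b$, no difference $\mu_i-\mu_j$ with $i\ne j$ is zero or a root. Choose unit vectors $e_j$ of weight $\mu_j$, and let $v=\sum\sqrt{n_j}\,e_j$. Then $\langle\xi v,v\rangle=0$ for $\xi\in\mathrm{Lie}\,T$ and for every root vector $\xi$. By the Kempf--Ness theorem~\cite{KN}, $Gv$ is closed, so $v$ is not in the null cone. The restriction of an invariant to the span of the $e_j$ is $T$-invariant, hence a polynomial in a single monomial of degree $\sum n_j$. \qed

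\medskip

For (i), let $V$ be the sum of the irreducible representations with extremal weights $\mu_0,\dots,\mu_r$. It has size $O(b)$.

For (ii), let $Q$ be the root lattice and $f$ its index in the weight lattice. Choose the $\nu_j$ in $-\lambda+Q$; finitely many choices serve for all $\lambda$. If $f$ divides $b$, then every $\mu_j$ lies in $\lambda+Q$. The Weyl group acts irreducibly and nontrivially, so by compactness the weight polytope of $S_\lambda$ contains a ball about $0$ of radius proportional to $|\lambda|$. Every point of $\lambda+Q$ in this polytope is a weight. Hence the lemma applies with $b$ proportional to $|\lambda|$. \qed

\begin{Example}\rm
Let $G=SL_3$ and $d=3e$, where $e\ge4$. With $\nu_1,\nu_2$ the simple roots and $b=e-1$, the construction gives (up to scaling the coefficients) the ternary form
\[ x^{e-1}y^{e+1}z^{e}+x^{2e-1}z^{e+1}+x^{e}y^{2e-2}z^{2}. \]
It is not a null form, but a homogeneous invariant vanishes on it unless its degree is divisible by $(e-1)^2$.
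\end{Example}

\subsection{}
From now on $V$ has size at most $d$, and $\sigma=\sigma(V)$.

\begin{Lemma}\sl\label{lemma.weights}
There is a constant $c_1=c_1(G)\ge1$ with the following property. Put
\[ N=c_1d^{\,r},\qquad \gamma=1/(c_1d^{\,r-1}), \]
and let $S$ be a nonempty set of weights of $V$.
\begin{enumerate}
\item[(a)] If $0$ lies in the convex hull of $S$, then there is a relation $\sum_{\mu\in S}n_\mu\mu=0$ with nonnegative integers $n_\mu$ and $1\le\sum n_\mu\le N$.
\item[(b)] Otherwise the convex hull is at distance at least $\gamma$ from $0$.
\end{enumerate}
\end{Lemma}

\demo For (a), a minimal such $S$ has at most $r+1$ elements and a unique relation up to scalars. By Cramer's rule its coefficients may be taken to be minors of order at most $r$ in the integer coordinates of the weights.

For (b), the nearest point of the hull is the foot of the perpendicular from $0$ to the affine span of some linearly independent $\mu_1,\dots,\mu_j\in S$. Its length is
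\[ |\mu_1\wedge\dots\wedge\mu_j|\,/\,|(\mu_2-\mu_1)\wedge\dots\wedge(\mu_j-\mu_1)|. \]
The numerator is bounded below since the $\mu_i$ lie in a fixed lattice, and the denominator is at most $(2d)^{r-1}$. \qed

\subsection{Volumes in the quotient}
For a closed subvariety $Z\subseteq Y$, let $h_Z(k)$ be the dimension of the space of functions on $Z$ given by invariants of degree at most $k$.

\begin{Proposition}\sl\label{prop.volume}
If $Z$ is irreducible of dimension $q\ge1$, then
\[ h_Z(k)\ge(1-o(1))\,\frac{k^q}{q!\,N\sigma^{q-1}}\qquad\text{as }k\to\infty. \]
\end{Proposition}

\demo Replacing the ideal of $Z$ by its ideal of top-degree parts changes neither the function $h_Z$ nor the dimension. After passing to a component of dimension $q$, we may therefore assume that $Z$ is stable under scalars.

Let $q=1$. Then $Z=\pi(\CC v)$ for some $v\ne0$ with closed orbit, and $h_Z(k)\sim k/g$, where $g$ is the greatest common divisor of the degrees of the homogeneous invariants not vanishing at $v$. If $\zeta$ is a primitive $g$-th root of unity, then $\pi(\zeta v)=\pi(v)$, so $\zeta v=tv$ for some $t\in G$. We may replace $t$ by its semisimple part, and after translating $v$ we may assume $t\in T$. Every weight occurring in $v$ then takes the value $\zeta$ at $t$. The convex hull of these weights contains $0$, since $v$ is not in the null cone. By Lemma~\ref{lemma.weights}(a), $\zeta^n=1$ for some $1\le n\le N$. Thus $g\le N$.

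Let $q\ge2$. Some homogeneous invariant $f$ of degree $1\le e\le\sigma$ does not vanish on $Z$. If $Z'$ is a component of $Z\cap\{f=0\}$, then $\dim Z'=q-1$ and $h_Z(k)\ge h_Z(k-e)+h_{Z'}(k)$. The result follows by summation and induction. \qed

\subsection{Integrals along the fibres}
For $t\ge0$, let
\[ \B_t=K\cdot\exp\{\xi\in\gp:|\xi|\le t\}, \]
the preimage of a ball in the symmetric space of $G$. Then $\B_t^{-1}=\B_t$ and $\B_t\B_{t'}\subseteq\B_{t+t'}$. The Haar measure of $\B_t$ is $O(e^{c_2t})$ for a constant $c_2=c_2(G)$. On a representation of size at most $\ell$, the elements of $\B_t$ have operator norm at most $e^{\ell t}$.

The next lemma is a version of the use of the weight margin $\gamma$ in~\cite{BFGOWW}.

\begin{Lemma}\sl\label{lemma.contract}
Let $L\subseteq Y$ be compact. There is $\rho_0\ge1$ such that, for $\rho\ge\rho_0$, every $z\in\pi^{-1}(L)$ with $|z|\le\rho$ can be written as $gz_0$, with $|z_0|\le\rho_0$ and $g\in\B_t$, where $t=4\gamma^{-1}\log\rho+1$.
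\end{Lemma}

\demo Let $z$ be a unit vector in the null cone. By the Hilbert--Mumford criterion and the Iwasawa decomposition, some $K$-translate of $z$ has weights whose convex hull misses $0$. By Lemma~\ref{lemma.weights}(b), there is a unit vector $\xi\in\gp$ with $\langle\xi z,z\rangle\le-\gamma$. By compactness there is $\eta\in(0,1]$ such that every $z\ne0$ with $z/|z|$ close enough to the null cone satisfies
\[ |\exp(\eta\xi)\,z|\le e^{-\eta\gamma/4}|z| \]
for some unit vector $\xi\in\gp$. This applies to all $z\in\pi^{-1}(L)$ with $|z|>\rho_0$, if $\rho_0$ is large. Repeat the step until the norm is at most $\rho_0$. At most $1+4(\eta\gamma)^{-1}\log\rho$ steps are needed, and each uses an element of $\B_\eta$. \qed

\medskip

For an $(s,0)$-form $u$ on a complex manifold of dimension $s$, write $|u|^2$ for the positive measure $(\sqrt{-1})^{s^2}u\wedge\bar u$.

\begin{Lemma}\sl\label{lemma.integral}
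Let $W\subseteq V$ be an irreducible $G$-stable variety of dimension $s$, and $u$ a polynomial $s$-form on $V$ which lies in a representation of size at most $\ell$. Let $L\subseteq Y$ be compact, with $W_L=W\cap\pi^{-1}(L)$ contained in the smooth locus $W_\reg$. Let $\phi$ be a $G$-invariant function on $W$ such that $e^{-\phi}$ is integrable near each point of $W_L$. Then
\[ \int_{W_L}|u|^2\,e^{-\phi}\,(1+|z|^2)^{-a}<\infty,\qquad\text{where }\; a=\frac{2(2\ell+c_2)}{\gamma}+1. \]
\end{Lemma}

\demo Let $\Omega=\{z\in W_L:|z|\le\rho_0\}$, and $\Omega_1=\B_1\Omega$, a compact subset of $W_L$. For $g\in\B_{t+1}$,
\[ \int_{g\Omega_1}|u|^2e^{-\phi}=\int_{\Omega_1}|g^*u|^2e^{-\phi}=O(e^{2\ell t}). \]
A point of $g\Omega$ lies in $g'\Omega_1$ for every $g'\in g\B_1$. Integrating the last estimate over $\B_{t+1}$ therefore shows that the integral of $|u|^2e^{-\phi}$ over $\B_t\Omega$ is $O(e^{(2\ell+c_2)t})$. By Lemma~\ref{lemma.contract}, its integral over $W_L\cap\{|z|\le\rho\}$ is $O(\rho^{2a-2})$. Now sum over dyadic shells. \qed

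\section{A cone of bounded dimension around an orbit}\label{section.cone}

\subsection{}
Fix $0<\eps\le1$, and put $s_0=\lceil6\dim G/\eps\rceil$. Throughout this section $d$ is large in terms of $G$ and $\eps$. The word \emph{form}, without a prefix, means a homogeneous polynomial.

\begin{Proposition}\sl\label{prop.cone}
Let $0\ne v\in V$. There exist an irreducible $G$-stable cone $W\subseteq V$ of dimension $s\le s_0$, linear forms $x_1,\dots,x_s$, and a form $J$ of degree at most $d^\eps$, with the following properties. Write $dx=dx_1\wedge\dots\wedge dx_s$.
\begin{enumerate}
\item[(i)] The point $v$ lies in $W_\reg$, and $J$ does not vanish identically on $Gv$. The set $W\cap\{J\ne0\}$ is smooth, and $dx$ has no zero on it.
\item[(ii)] If $u$ is a holomorphic $s$-form on $W_\reg$ with $\int|u|^2(1+|z|^2)^{-b}<\infty$, then $Ju=F\,dx$ for a polynomial $F$ of degree at most $b+\deg J$.
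\item[(iii)] If the same forms of degree at most $d^\eps$ vanish on $Gv$ and on $Gv'$, then {\rm(i)} also holds for $v'$.
\end{enumerate}
\end{Proposition}

The proof occupies the rest of the section. Let $\Gamma$ be the closure of $\CC^*Gv$, and $B=\CC[\Gamma]$, a graded domain. The orbit map embeds $B_k$ in the part of $\CC[G]$ with highest weights of length at most $kd$. By Weyl's dimension formula,
\begin{equation}\label{hilbert}
\dim B_k\le c_3\,(kd)^{\dim G}\qquad(k\ge1),
\end{equation}
where $c_3=c_3(G)$.

\subsection{Choice of coordinates}
Let $x_1$ be a linear form which is nonzero on $\Gamma$. Having chosen $x_1,\dots,x_i$, let $B^i$ be the subalgebra of $B$ which they generate. If there is a linear form $l$ for which
\[ B^i_i\oplus B^i_{i+1}\longrightarrow B_{i+1},\qquad(P,Q)\longmapsto Pl-Q \]
is injective, put $x_{i+1}=l$. Then $\dim B^{i+1}_{i+1}\ge2\dim B^i_i$. By~(\ref{hilbert}), the process stops at some $i=O(\log d)$.

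For this $i$, the forms $x_1,\dots,x_i$ are linearly independent. Moreover, for \emph{every} linear form $l$ we can choose forms $P_l,Q_l$ in $x_1,\dots,x_i$, of degrees $i$ and $i+1$, such that
\begin{equation}\label{PQ}
P_l\,l=Q_l\ \text{ on }\Gamma,\qquad P_l\not\equiv0\ \text{ on }\Gamma.
\end{equation}
Write $\ux_0=(x_1,\dots,x_i):V\to\CC^i$.

\subsection{}
Let $Z(k)\subseteq\CC^i$ be the zero set of those forms in $x_1,\dots,x_i$ which have degree at most $k$ and vanish on $\Gamma$. Let $\delta(k)\ge1$ be the largest dimension of a component of $Z(k)$ containing $\ux_0(\Gamma)$. It is a non-increasing function of $k$. The degree $k$ part of the coordinate ring of such a component is a quotient of $B^i_k$, so
\[ \binom{k+\delta(k)-1}{\delta(k)-1}\le\dim B_k. \]
Let $k_0=\lceil d^{\eps/2}\rceil$. If $\delta(k_0)>s_0$, this gives $\dim B_{k_0}\ge d^{\,3\dim G}/s_0!$, which contradicts~(\ref{hilbert}). Hence $\delta(k_0)\le s_0$.

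We now use a pigeonhole argument familiar from zero estimates (compare~\cite{Philippon}). Let $M=5i^2$. Two consecutive terms of the sequence $\delta(k_0),\delta(Mk_0),\dots,\delta(M^{s_0}k_0)$ must agree. So there is an integer $k$ with
\[ \delta(k)=\delta(Mk)=s\le s_0,\qquad Mk\le M^{s_0}k_0\le d^\eps. \]
Let $W_0$ be an $s$-dimensional component of $Z(Mk)$ containing $\ux_0(\Gamma)$. It is also a component of $Z(k)$. By construction,
\begin{equation}\label{same}
\begin{gathered}
\text{a form in $x_1,\dots,x_i$ of degree at most $Mk$}\\
\text{vanishes on $W_0$ if and only if it vanishes on $\Gamma$.}
\end{gathered}
\end{equation}

\begin{Lemma}\sl
There are forms $f_1,\dots,f_{i-s}$ in $x_1,\dots,x_i$, of degree at most $ik$, which vanish on $W_0$ and have independent differentials at its general point.
\end{Lemma}

\demo The argument goes back to Esnault and Viehweg~\cite{EV}. Assume $s<i$. Let $\ga$ be the ideal sheaf on $\P^{i-1}$ generated by the equations of $Z(k)$, so that $\ga(k)$ is globally generated. Let $t$ be its log canonical threshold at the generic point of $\P W_0$; then $t\le i-s$. At that point the multiplier ideal $\J=\J(\ga^t)$ is proper and radical, so it is the ideal of $\P W_0$. By Nadel's vanishing theorem~\cite[\S9.4]{Lazarsfeld}, $H^q(\J(j))=0$ for $q>0$ and $j+i>tk$. Hence $\J$ is $ik$-regular, and $\J(ik)$ is globally generated. \qed

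\medskip

After renumbering $x_1,\dots,x_i$, the determinant
\[ J_0=\det(\partial f_a/\partial x_{s+b})_{1\le a,b\le i-s} \]
is not identically zero on $W_0$. (If $s=i$, then $J_0=1$.) Its degree is at most $i^2k$, so by~(\ref{same}) it is not identically zero on $\Gamma$.

\subsection{Lifting to $V$}
By (\ref{PQ}) and~(\ref{same}), $\Phi(l)=Q_l/P_l$ is a rational function on $W_0$. We will use the following observation. Let $F$ be a form in $x_1,\dots,x_i$ and $n$ further symbols, of degree at most one in each symbol, with $\deg F+ni\le Mk$. Then
\begin{equation}\label{transfer}
\begin{gathered}
F(x,l_1,\dots,l_n)=0\ \text{ on }\Gamma\\
\Longrightarrow\quad F(x,\Phi(l_1),\dots,\Phi(l_n))=0\ \text{ on }W_0.
\end{gathered}
\end{equation}
Indeed, after multiplication by $\prod P_{l_j}$ the second expression becomes a form in $x_1,\dots,x_i$ of degree $\deg F+ni$ which vanishes on $\Gamma$.

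By~(\ref{transfer}), $\Phi$ is linear in $l$, and $\Phi(x_a)=x_a$ for $a\le i$. So $\Phi$ is a rational map $W_0\dashrightarrow V$, homogeneous of degree one, and a right inverse of $\ux_0$. Let $W$ be the closure of its image. It is an irreducible cone of dimension $s$, and it contains $\Gamma$ by~(\ref{PQ}).

Complete $x_1,\dots,x_i$ to a basis $x_1,\dots,x_D$ of $V^*$, choosing the new elements generally. For $a>i$, put
\[ f_{a-s}=P_{x_a}x_a-Q_{x_a}. \]
The forms $f_1,\dots,f_{D-s}$ vanish on $W$. Their Jacobian with respect to $x_{s+1},\dots,x_D$ is
\begin{equation}\label{jacobian}
J_0\prod_{a>i}P_{x_a},
\end{equation}
which is nonzero at a general point of $\Gamma$. Near such a point $W$ is therefore smooth, and is defined by the $f_a$.

Let $\xi\in\mathrm{Lie}\,G$. Each $\xi f_a$ vanishes on $\Gamma$, because $\Gamma$ is $G$-stable. By the chain rule, it is an expression of the kind allowed in~(\ref{transfer}). For $a\le i-s$, it has degree at most $ik$ and involves the $i$ symbols $\xi x_1,\dots,\xi x_i$. For $a>i-s$, it has degree $i+1$ and involves also $x_{a+s}$ and $\xi x_{a+s}$. In both cases $\deg F+ni\le5i^2k$. Hence every $\xi f_a$ vanishes on $W$, and $\xi$ is tangent to $W$. Since $G$ is connected, $W$ is $G$-stable. Its singular locus is stable under $\CC^*\times G$ and does not contain $\Gamma$, so $v\in W_\reg$.

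\subsection{}
Let $p=\min(D,i+s)$ and $\ux=(x_1,\dots,x_p)$. As the new coordinates are general, $\ux$ is a finite map on $W$. It is birational onto its image $W'$, because $\ux_0$ is birational on $W$. Put
\[ J=J_0\prod_{a=i+1}^{p}P_{x_a},\qquad
\Y=\{f_1=\dots=f_{p-s}=0,\ J\ne0\}\subseteq\CC^p. \]
Then $\deg J\le i^2k+si\le d^\eps$, and $J$ is not identically zero on $Gv$. Since $J$ is the Jacobian of $f_1,\dots,f_{p-s}$ with respect to $x_{s+1},\dots,x_p$, the set $\Y$ is a manifold with local coordinates $x_1,\dots,x_s$. One of its connected components is $W'\cap\{J\ne0\}$. A finite birational map onto a smooth variety is an isomorphism, so $\ux$ identifies $W\cap\{J\ne0\}$ with this component. This proves (i).

For (ii), we use the Ohsawa--Takegoshi--Manivel theorem (\cite{Manivel}, \cite[\S4]{Demailly2}) in the following form. \emph{Let $f_1,\dots,f_n$ be bounded holomorphic functions on a bounded pseudoconvex domain in $\CC^p$, such that $df=df_1\wedge\dots\wedge df_n$ is nowhere zero on their common zero set. A holomorphic function $h$ on this set with $\int|h|^2|df|^{-2}\,d\mathrm{vol}<\infty$ extends to a square-integrable holomorphic function on the domain.}

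Expand $u$ in a Fourier series under the scalar action of the unit circle. The $j$-th term is holomorphic, is homogeneous of weight $j$ under scalars, and satisfies the same integrability condition as $u$. Its mass on the shell $\rho\le|z|\le2\rho$ is proportional to $\rho^{2j}$, so it vanishes unless $0<j<b$. We may thus assume that $u$ is homogeneous of weight $j<b$.

Define $h$ on $\Y$ to be $Ju/dx$ on $W'$, and zero on the other components. On $\Y$, the measure $|df|^{-2}d\mathrm{vol}$ is a constant multiple of $|dx|^2/|J|^2$. Since $\ux$ is proper on $W$, the integral of $|h|^2|df|^{-2}$ over the part of $\Y$ in the unit ball is finite. Apply the extension theorem to the unit ball with $\{J=0\}$ removed. The extension is square-integrable, so it is holomorphic on the whole ball. Now $h$ is homogeneous of degree $j-s+\deg J$. The Taylor component of this degree is a form $F$ with
\begin{equation}\label{extension}
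Ju=F\,dx\ \text{ on }W_\reg,\qquad F=0\ \text{ on }\Y\setminus W'.
\end{equation}
This proves (ii).

For (iii), note that the $f_a$, the $P_{x_a}$ and $J_0$ all have degree at most $d^\eps$. So the $f_a$ vanish on $Gv'$, while~(\ref{jacobian}) is nonzero at a general point $z\in Gv'$. In particular $\ux(z)\in\Y$. Apply~(\ref{extension}) to $u=dx$. The resulting form $F$ has degree $\deg J$ and agrees with $J$ on $W$. It is therefore nonzero on $Gv$, and hence at $z$. It follows that $\ux(z)\in W'$, and so $\ux_0(z)\in W_0$. The equations $f_a(z)=0$ now say that $z=\Phi(\ux_0(z))\in W$. Since $J(z)\ne0$, this is a smooth point of $W$, and so is $v'$. The proposition is proved. \qed

\section{Isolating a fibre}\label{section.isolate}

\subsection{}
In this section we adapt the argument of Angehrn and Siu (see \cite{AS} and~\cite[\S10.4]{Lazarsfeld}), measuring dimensions in the quotient and singularities upstairs. Let $W\subseteq V$ be an irreducible $G$-stable cone of dimension at most $s_0$, not contained in the null cone. Put
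\[ U=\pi(W)\setminus\pi(W\setminus W_\reg),\qquad W^\circ=W\cap\pi^{-1}(U). \]
Then $W^\circ$ is smooth, and contains every closed orbit lying in $W_\reg$.

For a finite-dimensional space $\Lambda\subseteq A$ which is not identically zero on $W$, let $|\Lambda|^2$ be the sum of the squared moduli of a basis. A \emph{potential} is a function
\[ \phi=\sum_j c_j\log|\Lambda_j|^2, \]
where the $c_j$ are positive rationals. If $\Lambda_j$ consists of invariants of degree at most $k_j$, we say that $\phi$ has \emph{cost} $\kappa=\sum c_jk_j$. Then $\phi$ is $G$-invariant and plurisubharmonic, and $\phi\le\kappa\log(1+|z|^2)+O(1)$.

The points of $W^\circ$ near which $e^{-\phi}$ is not integrable form the zero set of a multiplier ideal. This set is Zariski closed and $G$-stable, so its image $E(\phi)\subseteq U$ is closed. A point $y$ lies in $E(\phi)$ if and only if $e^{-\phi}$ is non-integrable near every point of the closed orbit over $y$.

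Fix a real number $\tau\ge1$ such that
\begin{equation}\label{tau}
N\sigma^{q-1}\le\tau^q\qquad\text{for }1\le q\le s_0.
\end{equation}

\begin{Proposition}\sl\label{prop.isolate}
Let $\Sigma\subseteq U$ consist of one or two points. There is a potential $\phi$ of cost at most $12s_0^2\tau$ such that $\Sigma\subseteq E(\phi)$, and some point of $\Sigma$ is isolated in $E(\phi)$.
\end{Proposition}

\subsection{}
The inductive step is the following.

\begin{Lemma}\sl\label{lemma.cut}
Suppose that either $Z$ is an irreducible component of $E(\phi)$, or $Z=U$ and $\phi=0$. Let $q=\dim Z\ge1$ and $y\in Z$. There is a potential $\psi=c\log|\Lambda|^2$ of cost at most $3(q+1)\tau$ such that
\begin{itemize}
\item the zero set of $\Lambda$ in $Y$ has dimension less than $q$;
\item $y\in E((1-\eta)\phi+\psi)$ for all sufficiently small rational $\eta>0$.
\end{itemize}
\end{Lemma}

\demo Let $\mu$ be a large integer, $k=\lceil2\tau\mu\rceil$ and $c=(q+1)/\mu$. Then $ck\le3(q+1)\tau$. Let $I_k$ be the space of invariants of degree at most $k$ which vanish on $Z$. For large $\mu$ it generates the ideal of the closure $\overline Z$, and by Proposition~\ref{prop.volume} and~(\ref{tau}),
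\[ h_{\overline Z}(k)>\binom{\mu-1+q}{q}. \]
For a smooth point $w$ of $Z$, let $\Lambda_w$ be the space of invariants of degree at most $k$ whose restrictions to $Z$ vanish to order at least $\mu$ at $w$. By the last inequality, it contains $I_k$ properly.

We claim that for small $\eta$ and general $w$,
\begin{equation}\label{general}
w\in E\big((1-\eta)\phi+c\log|\Lambda_w|^2\big).
\end{equation}
First let $Z$ be a component of $E(\phi)$. On a log resolution of the ideals occurring in $\phi$, there is a prime divisor $\E$ which dominates $Z$ and has log discrepancy at most $0$ for $\phi$. Let $e$ be the order of $\phi$ along $\E$. Over a general $w$ there is a point of $\E$, lying on no other divisor of the resolution, at which $\E\to Z$ is a submersion. Choose local coordinates $\zeta_0,\zeta_1,\dots$ there, such that $\E=\{\zeta_0=0\}$ and $\zeta'=(\zeta_1,\dots,\zeta_q)$ restricts on $\E$ to local coordinates of $Z$ centred at $w$. Then $|\Lambda_w|=O(|\zeta_0|+|\zeta'|^\mu)$. Including the Jacobian of the resolution, the density to be integrated is at least a constant times
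\[ |\zeta_0|^{-2+2\eta e}\,(|\zeta_0|+|\zeta'|^\mu)^{-2c}. \]
Integration over $|\zeta_0|\le|\zeta'|^\mu$ leaves at least a constant times $|\zeta'|^{2\mu\eta e-2(q+1)}$. This is not integrable near $0\in\CC^q$ if $\eta\le1/(\mu e)$. If instead $Z=U$ and $\phi=0$, take a point at which $W^\circ\to U$ is a submersion. The density is then at least a constant times $|\zeta'|^{-2(q+1)}$. This proves the claim.

It remains to let $w$ tend to $y$. Choose a smooth irreducible curve $\Delta$, a point $0\in\Delta$, and a morphism $w:\Delta\to Z$ with $w(0)=y$, such that~(\ref{general}) holds at $w(t)$ for general $t$. The spaces $\Lambda_{w(t)}$, for general $t$, extend to a family over $\Delta$ in a Grassmannian. Let $\Lambda$ be its member at $0$. It contains $I_k$ properly, so its zero set is a proper closed subset of $\overline Z$.

Let $\J$ be the multiplier ideal on $W^\circ\times\Delta$ of the resulting family of potentials. Its zero set is closed and $G$-stable, and so has closed image in $U\times\Delta$. We use the restriction theorems~\cite[\S9.5]{Lazarsfeld}: the restriction of $\J$ to $W^\circ\times\{t\}$ contains the multiplier ideal of the $t$-th potential, and equals it for general $t$. By the equality, the image contains $(w(t),t)$ for general $t$, and hence it contains $(y,0)$. By the inclusion at $t=0$, we get $y\in E((1-\eta)\phi+c\log|\Lambda|^2)$. \qed

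\subsection{}
We now prove Proposition~\ref{prop.isolate}. Call $y\in E(\phi)$ \emph{critical} for $\phi$ if $y\notin E((1-\eta)\phi)$ for every $\eta>0$. Call $\phi$ \emph{admissible} if $\Sigma\subseteq E(\phi)$ and some point of $\Sigma$ is critical. In that case, let $q(\phi)$ be the largest local dimension of $E(\phi)$ at a critical point of $\Sigma$.

Note that $\dim U\ge1$, since $W$ is a cone not contained in the null cone. Apply the lemma with $Z=U$ at each point of $\Sigma$, and let $\psi$ be the sum of the resulting potentials. Let $\theta\in(0,1]$ be least such that $\Sigma\subseteq E(\theta\psi)$. (Such thresholds are attained and rational, as one sees on a log resolution.) Then $\theta\psi$ is admissible, and $q(\theta\psi)<\dim U$.

Now let $\phi$ be admissible. If a critical point of $\Sigma$ is isolated in $E(\phi)$, we are done. Otherwise, for each critical point $y\in\Sigma$, apply the lemma to a component of $E(\phi)$ through $y$, and let $\psi$ be the sum of the resulting potentials. Choose $\eta$ small enough for the lemma, and so that any non-critical point of $\Sigma$ lies in $E((1-2\eta)\phi)$. Put
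\[ \phi'=(1-\eta)\phi+\theta\psi, \]
where $\theta\in(0,1]$ is least such that $\Sigma\subseteq E(\phi')$. A point at which this threshold is attained is critical for $\phi'$, so $\phi'$ is admissible. Any point of $\Sigma$ which is critical for $\phi'$ is critical for $\phi$. Near such a point $E((1-\eta)\phi)$ is empty, so $E(\phi')$ lies in the union of the zero sets of the new spaces $\Lambda$. Hence $q(\phi')<q(\phi)$.

The process therefore stops, and the total cost is at most
\[ \sum_{q=1}^{s_0}6(q+1)\tau\le12s_0^2\tau. \]
\qed

\section{The upper bounds}\label{section.upper}

\subsection{}
We prove Theorem~\ref{theorem.upper}. We may assume that $\eps\le1$ and, by enlarging the constant, that $d$ is as large as \S\ref{section.cone} requires. Let $X=Gv$ and $X'=Gv'$ be distinct closed orbits, and put $y=\pi(v)$ and $y'=\pi(v')$.

\medskip

\noindent{\bf Case I.} Some form $\Theta$ of degree at most $d^\eps$ vanishes on exactly one of the two orbits. (This happens whenever one of them is $\{0\}$.) Name the orbits so that $\Theta$ vanishes on $X'$; then $v\ne0$. Let $\Sigma=\{y\}$.

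\medskip

\noindent{\bf Case II.} There is no such form. Let $\Theta=1$ and $\Sigma=\{y,y'\}$.

\medskip

Apply Proposition~\ref{prop.cone} to $v$. By (i) and (iii), $\Sigma\subseteq U$. Let $\phi$ be the potential given by Proposition~\ref{prop.isolate}, of cost $\kappa\le12s_0^2\tau$. We may assume that $y$ is isolated in $E(\phi)$, since in Case II the two orbits have the same properties.

The pairing $(F_1,F_2)\mapsto\R(F_1F_2)$ on $\CC[X]$ is nondegenerate, because its kernel is a proper $G$-stable ideal. The function $\Theta J$ is nonzero on the irreducible variety $X$. So there is a polynomial $P$ on $V$ such that
\begin{equation}\label{pairing}
\R(P\,\Theta J)=1\quad\text{on }X.
\end{equation}
We may discard all isotypic components of $P$ except those dual to the components of $\Theta J$. The $s$-form $u=P\,dx$ then lies in a representation of size at most $\ell=2d^{1+\eps}+s_0d$. The exponent in Lemma~\ref{lemma.integral} is therefore
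\[ a=2(2\ell+c_2)/\gamma+1=O(d^{\,r+\eps}), \]
with a constant depending only on $G$ and $\eps$.

\subsection{}
Embed $Y$ in an affine space by homogeneous generators of $A$. Let $\chi_0$ be a smooth real function on that space, equal to $1$ near $y$. Take its support to be compact, and so small that it misses $y'$, meets $\pi(W)$ only inside $U$, and meets $E(\phi)$ only at $y$. Put $\chi=\chi_0\circ\pi$, and
\[ \psi_0=\log(1+|z|^2)+\eta\log(1+|\pi(z)|^2),\qquad
\Psi=\phi+a\log(1+|z|^2)+\psi_0, \]
where $\eta$ is the reciprocal of the largest degree of the chosen generators. Then
\begin{equation}\label{growth}
\Psi\le b\log(1+|z|^2)+O(1),\qquad\text{where }\; b=\kappa+a+2.
\end{equation}
The form $\omega=\sqrt{-1}\,\partial\dbar\psi_0$ is K\"ahler on $W_\reg$. The second term of $\psi_0$ ensures that $|\dbar\chi|_\omega$ is bounded.

We use H\"ormander's theorem in the following form~\cite{Demailly1}. \emph{On a Stein manifold of dimension $s$ with a K\"ahler form $\omega$, let $\Psi$ be plurisubharmonic with $\sqrt{-1}\,\partial\dbar\Psi\ge\omega$. Then every $\dbar$-closed $(s,1)$-form which is square-integrable for $\omega$ and $e^{-\Psi}$ is equal to $\dbar w$, for some $w$ with $\int|w|^2e^{-\Psi}<\infty$.}

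Apply this to $\dbar\chi\wedge u$ on the smooth affine variety $W\cap\{J\ne0\}$. This form is supported over a compact subset of $U\setminus E(\phi)$, so it is square-integrable by Lemma~\ref{lemma.integral}. Put $u'=\chi u-w$. It is holomorphic and locally square-integrable on $W_\reg$, so it extends holomorphically across $\{J=0\}$. By~(\ref{growth}), and by Lemma~\ref{lemma.integral} with $\phi=0$,
\[ \int|u'|^2(1+|z|^2)^{-b}<\infty. \]
Proposition~\ref{prop.cone}(ii) now gives a polynomial $F$ of degree at most $b+d^\eps$ with $Ju'=F\,dx$.

Near $X$ we have $\chi=1$, so $w=u-u'$ is holomorphic there. The measure $|w|^2e^{-\phi}$ is locally finite, while $e^{-\phi}$ is not integrable near any point of $X$. Hence $w$ vanishes at every point of $X$. It follows that $F=JP$ on $X\cap\{J\ne0\}$, and so on all of $X$. In Case II we have $\chi=0$ near $X'$, and the same argument shows that $F=0$ on $X'$.

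In both cases $\Theta F$ vanishes on $X'$. By~(\ref{pairing}), the invariant $\R(\Theta F)$ takes the value $1$ on $X$ and $0$ on $X'$. Its degree is at most $b+2d^\eps$. We have shown that, for any $\tau$ satisfying~(\ref{tau}),
\begin{equation}\label{main}
\bsep(V)\le12s_0^2\,\tau+c_4\,d^{\,r+\eps},
\end{equation}
where $c_4=c_4(G,\eps)$.

\subsection{}
Let $m=\bsep(V)$, which is finite. If $m\le N$, there is nothing to prove. Otherwise, since $\sigma\le m$, condition~(\ref{tau}) holds for $\tau=m\,(N/m)^{1/s_0}$. Then~(\ref{main}) reads
\[ m\le12s_0^2\,m\,(N/m)^{1/s_0}+c_4\,d^{\,r+\eps}. \]
One of the two terms on the right is at least $m/2$. Hence
\[ m\le\max\{(24s_0^2)^{s_0}N,\ 2c_4\,d^{\,r+\eps}\}. \]
Since $N=c_1d^{\,r}$, this proves Theorem~\ref{theorem.upper}. \qed

\subsection{The Koszul complex}\label{section.koszul}
Finally we prove Theorem~\ref{theorem.generators}. Let $q=\dim Y$; we may assume $q\ge1$. The ring $A$ is Cohen--Macaulay~\cite{HR}, and its Hilbert series is a rational function of degree at most $0$ (see~\cite{Kempf}). So its only nonzero local cohomology module at the irrelevant ideal is $H^q(A)$, and this vanishes in positive degrees.

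Let $\K_\bullet$ be the Koszul complex on a homogeneous basis of $A_1\oplus\dots\oplus A_\sigma$. Its homology has finite length, by the definition of $\sigma$. The two local cohomology spectral sequences of $\K_\bullet$ therefore show that $H_0(\K_\bullet)$ is a subquotient of $H^q(\K_q)$. Now $\K_q$ is a sum of modules $A(-e)$ with $e\le q\sigma$, so $H_0(\K_\bullet)$ vanishes in degrees above $q\sigma$. Thus every homogeneous invariant of larger degree is a sum of products of invariants of smaller degree. \qed

\medskip

The loss of $d^\eps$ in Theorem~\ref{theorem.upper} comes only from the degree of $J$. Lowering that degree raises the dimension of $W$, and with it the constant $(24s_0^2)^{s_0}$. We expect that the loss is an artefact of the method.

\begin{Conjecture}\sl
For representations of size at most $d$, we have $\sigma(V)=O(d^{\,r})$, with a constant depending only on $G$.
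\end{Conjecture}

\end{document}
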